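\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\FPNP}{\mathrm{FP}^{\mathrm{NP}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pTrace}{\textsc{Trace}}
\newcommand{\pZero}{\textsc{Zero}}
\newcommand{\pCheck}{\textsc{Check}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\mcV}{\mathcal{V}}
\newcommand{\mcD}{\mathcal{D}}

\title{Superlinear Lower Bounds for Logarithmic Depth\\
Linear Circuits Using an NP Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time algorithm with an $\NP$ oracle that
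constructs $n\times n$ matrices for which every linear circuit of depth
$O(\log n)$ has size $\Omega(n\log\log n/\log\log\log n)$. The bound is
unconditional. It holds over a prime field $\F_p$, where $p$ has $n^{O(1)}$
bits and is output by the algorithm. It also holds for integer matrices with
entries of $n^{O(1)}$ bits, against circuits with arbitrary integer
coefficients. Over these rings, this solves Valiant's 1977 lower bound problem
with $\FPNP$ as the notion of explicitness. The proof shows that if the
algorithm meets no hard matrix, then a product of integer matrices can be
verified with fewer scalar equations than it is able to encode.
\end{abstract}

\section{Introduction}

Is there an efficiently constructible matrix that has no linear circuit of
linear size and logarithmic depth? Valiant \cite{Val77} raised this question in
1977, and showed that a sufficiently rigid matrix would answer it. The Remote
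Point Problem was proposed by Alon, Panigrahy and Yekhanin \cite{APY09} as a
step towards such matrices. Arvind and Srinivasan \cite{AS10} parallelized their
algorithm and extended it to groups. Over finite fields the remoteness achieved
has since improved only slightly \cite{Vol26}, and Li, Ren and Zhong
\cite{LRZ26} have shown that the problem is hard under a version of the Learning
Parity with Noise assumption. In this paper we return to the circuit question
itself.

Superlinear lower bounds are known for circuits over $\mathbb{C}$ with bounded
coefficients \cite{Mor73}. They are also known for matrices whose entries are
exponentially long or generate fields of exponential degree \cite{SS97,Lok09}.
Polynomial-time constructions have rigidity $\Omega(\frac{n^2}{r}\log\frac nr)$
for rank $r$ \cite{Fri93}, with recent improvements when $r$ is small
\cite{Alm26,CR26}. Alman and Chen \cite{AC19} showed that an $\NP$ oracle helps.
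Their construction was improved to rank $2^{\Omega(\log n/\log\log n)}$ by
Bhangale, Harsha, Paradise and Tal \cite{BHPT20}, and the method was extended to
remote points in \cite{CHLR23}. Valiant's argument, however, needs rank about
$n/\log\log n$. Matrices that are this rigid can be constructed by symmetric
alternation \cite{Li24}, which is not known to be possible with an $\NP$ oracle
alone.

\subsubsection*{Results of this paper}

\noindent\textbf{1.}~~We give $\FPNP$ algorithms that, on input $1^k$, output an
$n\times n$ matrix $M$ with $k\le n\le k^{O(1)}$ such that every linear circuit
of depth $O(\log n)$ for $M$ has size
\[
\Omega\!\left(\frac{n\log\log n}{\log\log\log n}\right).
\]
We do this in two settings (Theorem~\ref{thm_main}).
\begin{itemize}
\item[(a)] The algorithm also outputs a prime $p$ of $n^{O(1)}$ bits, and both
$M$ and the circuit are over $\F_p$.
\item[(b)] The entries of $M$ are integers of $n^{O(1)}$ bits. The circuit may
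use arbitrary integers or, more generally, arbitrary rationals whose
denominators avoid one fixed prime.
\end{itemize}
To our knowledge, no superlinear lower bound for an $\FPNP$ family was known in
either setting. Our bound is within a factor $\log\log\log n$ of what Valiant's
argument gives for maximally rigid matrices. We do not obtain it over a fixed
field such as $\F_2$; see Section~\ref{sec_discussion}.

\medskip
\noindent\textbf{2.}~~The matrices have a structured form of rigidity at rank
$n/2$ (Theorem~\ref{thm_incompressible}). They cannot be written as $S+FYG$,
where $Y$ is an arbitrary $\frac n2\times\frac n2$ matrix and $S,F,G$ have
circuits of nearly linear size and slightly sublogarithmic depth. We call such
matrices \emph{incompressible}. For fixed $S,F,G$, the matrices $S+FYG$ form a
coset of a small subgroup. Thus, as in \cite{APY09,AS10}, the task is to find a
point outside a union of cosets, but now the cosets are exponentially many.

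\medskip
The proof runs as follows. Suppose that every matrix we meet is compressible. We
show that an $N\times N$ integer matrix with very long entries is then, exactly,
the sum of three terms: a matrix with a shallow circuit, a matrix of low rank,
and a scalar multiple of a matrix with very short entries
(Section~\ref{sec_decomposition}). Over the integers, $E=0$ if and only if
$\tr(E^TE)=0$. We use this recursively to reduce a matrix identity $XY+Z=W$ to
$N^{1.02+o(1)}$ scalar equations (Section~\ref{sec_identities}). On the other
hand, one matrix product encodes $N^{1.26}$ independent scalar products. Hence
every system of integer equations can be shrunk. This speeds up nondeterministic
computation (Section~\ref{sec_certificates}), and a diagonal argument locates a
matrix at which the speedup breaks down (Section~\ref{sec_finding}).

The plan of contradicting a nondeterministic time hierarchy is due to Williams
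\cite{Wil13}, and was first used for rigidity in \cite{AC19}. Our diagonal
argument is that of Fortnow and Santhanam \cite{FS16}, made constructive as in
\cite{CLW20,RSW22}. Chukhin, Gajulapalli, Golovnev and Mihajlin \cite{CGGM26}
recently used a sum of squares as a deterministic identity test over $\Z$, to
prove a disjunction of Boolean and arithmetic lower bounds. Other borrowed tools
are credited where they appear. The main new ingredients are the decomposition
of Lemma~\ref{lemma_decomposition} and the recursive test of
Lemma~\ref{lemma_check}.

\section{Preliminaries}

Logarithms are to base $2$, and $\Z_q$ denotes the integers modulo $q$. An
integer has \emph{width} $b$ if its absolute value is at most $2^b$. A matrix or
an assignment has width $b$ if all its entries do. We write
$\|A\|^2=\tr(A^TA)$, and $\circ$ for the coordinatewise product of vectors.

\subsection{Linear Circuits and Compressible Matrices}

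A \emph{linear circuit} over a commutative ring is a directed acyclic multigraph
of in-degree at most $2$ whose edges are labelled by ring elements. Some sources
are designated as inputs and some vertices as outputs. The circuit computes the
matrix whose $(j,i)$ entry is the sum, over all paths from input $i$ to output
$j$, of the product of the labels on the path. Its \emph{size} is the number of
edges and its \emph{depth} is the length of a longest path.

An \emph{$(s,d)$-network} is a linear circuit with at most $s$ vertices and depth
at most $d$, in which out-degrees are also at most $2$ and the outputs are sinks
distinct from the inputs. We will use four simple facts.
\begin{itemize}
\item Reversing the edges of a network gives a network for the transpose.
\item Identifying the outputs of one network with the inputs of another gives a
network for the product.
\item Networks for $r$ matrices of dimension $n$ can be joined by binary trees
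into a network for any linear combination of them. This adds $O(rn)$ vertices
and $O(1+\log r)$ to the depth.
\item In a network of depth $d$, at most $2^d$ paths lead from a given input to
the outputs.
\end{itemize}

\begin{definition}
Let $n\ge 4$ be a power of $2$ and let $d(n)=\log n/(\log\log n)^3$. A matrix
$M\in\Z_q^{n\times n}$ is \emph{compressible} if $M=S+FYG$, where
$Y\in\Z_q^{n/2\times n/2}$ and each of $S,F,G$ is computed by an
$(n\log n,d(n))$-network over $\Z_q$.
\end{definition}

Compressibility is in $\NP$. So an $\FPNP$ algorithm can decide it, and can find
a compression when there is one. The next lemma is Valiant's argument
\cite{Val77}, stopped just before the structure of the low rank term is
discarded.

\begin{lemma}\label{lemma_valiant}
For every $c$ there is an $\varepsilon>0$ such that the following holds for all
large powers of two $n$ and all $q$. If $M\in\Z_q^{n\times n}$ has a linear
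circuit of depth at most $c\log n$ and size
$s\le\varepsilon n\log\log n/\log\log\log n$, then $M$ is compressible.
\end{lemma}

\begin{proof}
By a theorem of Hoover, Klawe and Pippenger \cite{HKP84}, a circuit with $n$
outputs, size $s$ and depth $d$ can be given out-degree $2$, by inserting copying
vertices, at size $O(s+n)$ and depth $O(d+\log n)$. So $M$ has a network with
$O(s+n)$ vertices and depth less than $2^r$, where $r=\log\log n+O(1)$.

Assign to each vertex the length of the longest path that ends in it. Classify
the edges by the most significant of the $r$ bits in which the numbers of their
endpoints differ. Deleting the $t$ smallest classes removes $O(t(s+n)/r)$ edges.
It leaves depth less than $2^{r-t}$, since the number formed by the other $r-t$
bits increases along every remaining edge. Choose $t=3\log\log\log n+O(1)$ so
that $2^{r-t}+2\le d(n)$. For small $\varepsilon$, at most $n/2$ edges are
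deleted.

Replace each deleted edge $(u,v)$ by an edge with the same label from $u$ to a
new output, and an edge labelled $1$ from a new input to $v$. Add isolated
vertices so that there are exactly $n/2$ new inputs and $n/2$ new outputs. The
result is an $(n\log n,d(n))$-network computing a map
$(x,y)\mapsto(Sx+Fy,\ Gx+Ay)$. The matrix $A$ is nilpotent because the original
graph is acyclic. In the original network, the values $y$ carried by the deleted
edges satisfy $y=Gx+Ay$. Hence $M=S+F(I-A)^{-1}G$.
\end{proof}

\subsection{Systems of Equations}

A \emph{system} is a list of equations $xy+z=w$, where each of $x,y,z,w$ is a
variable or one of the constants $0,1$. These two constants may be used wherever
a variable is expected. All assignments and solutions are over $\Z$.

With auxiliary variables, a sum, difference, product or divisibility condition
costs $O(1)$ equations. So does an inequality, by Lagrange's four squares
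theorem. Fixing a variable to a given integer of width $b\ge1$ costs $O(b)$
equations.

\subsection{Parameters, Provers and Verifiers}\label{sec_parameters}

A \emph{scale} is a sequence of integers $q_\beta$ with
$2^\beta\le q_\beta=O(2^\beta)$ that is computable from $1^\beta$ in $\FPNP$.
The least prime that is at least $2^\beta$ defines a scale. So does the least
power of a fixed prime that is at least $2^\beta$. Fix a scale.

Let $n_0$ be a large power of $2$. Put
\[
L=\log n_0,\qquad g=2^{\lceil(\log L)^2\rceil},\qquad
\Delta=L/\sqrt{\log L},\qquad \lambda=2^{\lceil 6\log L\rceil}.
\]
Let $N=n_0g^e$, where $e$ is the least integer for which $N\ge n_0^{100}$. Then
$\log N\le101L$ and $e=\Theta(L/\log g)$. We will repeatedly use the estimates
\begin{equation}\label{eq_small}
L^{O(1)}=g^{o(1)},\qquad g=N^{o(1)},\qquad
2^{\Delta}=N^{o(1)},\qquad L^{O(e)}=N^{o(1)}.
\end{equation}
The numbers $n_0,n_0g,\ldots,n_0g^e$ are called \emph{orders}.

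A \emph{verifier} is a deterministic random access machine that reads messages
from a prover. It uses no randomness, so the messages together are just a
certificate. The \emph{honest prover} is an $\FPNP$ algorithm running in time
$N^{O(1)}$. It will often ask its oracle to compress a matrix. The dimension of
this matrix will always lie between $\sqrt{n_0}$ and $N$, and the modulus will
be some $q_\beta$ with $L\le\beta\le N^{O(1)}$. If the matrix is incompressible,
the prover stops and outputs it. We then say that the prover \emph{gets stuck}.
Our goal is to make this happen.

A hypothesis such as $b\le N^{O(1)}$ allows any fixed exponent. The conclusion
is then asserted for all large enough $n_0$.

\section{Compressible Matrices and Integer Decompositions}
\label{sec_decomposition}

In this section we turn compressions modulo various $q_\beta$ into an exact
identity over $\Z$. We first lower the rank by compressing repeatedly; a related
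iteration is used in \cite{DGW19}. We then subtract a lift of the result and
divide by the modulus, as in $p$-adic lifting \cite{Dix82}. The modulus shrinks
together with the remainder, and so only $L^{O(1)}$ rounds are needed.

\begin{lemma}\label{lemma_decomposition}
Let $n>n_0$ be an order, and let $X\in\Z^{n\times n}$ have width $b$, where $b$
is an integer with $L^3\le b\le N^{O(1)}$. Unless it gets stuck, the honest
prover finds an identity
\[
X=S+PQ+cV
\]
over $\Z$ with the following properties.
\begin{enumerate}
\item $S$ is computed by a $(\lambda n,\Delta)$-network whose labels have width
$4b$.
\item $P$ is $n\times(n/g^2)$, $Q$ is $(n/g^2)\times n$, and both have width
$4b$.
\item $V$ has width $L^3$, and $2^{b-L^3}\le c\le2^{4b}$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $Y_0$ be any $n\times n$ matrix over $\Z_q$, where $q=q_\beta$ and
$\beta\ge L$. Note that $q\le2^{2\beta}$. Put $J=3\log g$, and find compressions
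$Y_{i-1}=S_i+F_iY_iG_i$ for $i=1,\ldots,J$. Then
\[
Y_0=\sum_{i=1}^{J}F_1\cdots F_{i-1}S_iG_{i-1}\cdots G_1
+(F_1\cdots F_JY_J)(G_J\cdots G_1).
\]
Each term of the sum has a network with $O(nL)$ vertices and depth
$O(JL/(\log L)^3)=O(L/\log L)$. The two factors in the last term have inner
dimension $n/g^3$. Represent the labels of the networks and the entries of these
two factors by integers in $[0,q)$, and evaluate the right hand side over $\Z$.
We call the result a \emph{lift} of $Y_0$. It is congruent to $Y_0$ modulo $q$,
and its entries are at most $J(2q)^{\Delta}+nq^2\le2^{\beta L^2}$.

Now put $R_0=X$ and $b_0=b$. Suppose that $R_j$ has width $b_j>L^3$. Let
$\beta_j=\lfloor b_j/L^2\rfloor$, and let $X_j$ be a lift of $R_j$ modulo
$q_{\beta_j}$. Then $X_j$ has width $b_j$. So
$R_{j+1}=(R_j-X_j)/q_{\beta_j}$ is an integer matrix of width
\[
b_{j+1}=b_j+1-\beta_j\le b_j\left(1-\frac1{2L^2}\right).
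\]
After $r=O(L^2\log b)=O(L^3)$ rounds we reach $b_r\le L^3$. With
$c_j=\prod_{i<j}q_{\beta_i}$, we have
\[
X=\sum_{j<r}c_jX_j+c_rR_r .
\]
Take $c=c_r$ and $V=R_r$. Since $\sum_{j<r}(\beta_j-1)=b-b_r$, we get
$b-L^3\le\sum_{j<r}\beta_j\le2b$. This gives the bounds on $c$.

Let $S$ be the sum of the $rJ$ network terms, with their coefficients $c_j$. It
has a network with $O(rJnL)\le\lambda n$ vertices and depth
$O(L/\log L)\le\Delta$. Form $P$ by placing the $r$ left factors side by side,
the $j$th multiplied by $c_j$. Form $Q$ by stacking the right factors. All these
labels and entries are at most $c$. The inner dimension is $rn/g^3\le n/g^2$,
and we pad it with zeros.
\end{proof}

The verifier will be told the shape of such a decomposition, including the
matrix $V$. The long integers in it will remain unknowns. We now make this
precise.

\begin{definition}
A \emph{letter} of order $n_0$, and likewise an \emph{expression} of order
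$n_0$, is an $n_0\times n_0$ array of variables. For an order $n>n_0$ there are
three kinds of letters.
\begin{itemize}
\item A \emph{network letter} $S$ is a $(\lambda n,\Delta)$-network with $n$
inputs and $n$ outputs, whose labels are variables.
\item A \emph{thin letter} is a formal product $PQ$, where $P$ is a column and
$Q$ is a row of $g$ expressions of order $n/g$. These expressions are its
\emph{blocks}.
\item A \emph{constant letter} $V$ is an $n\times n$ integer matrix of width
$L^3$.
\end{itemize}
An expression of order $n$ is a formal sum $S+PQ+cV$, where $c$ is a variable.
\end{definition}

Under any assignment, a letter or expression of order $n$ has a value in
$\Z^{n\times n}$, which we denote by the same symbol. The transpose of a letter
is a letter of the same kind. Every $0/1$ matrix, and every diagonal matrix of
variables, can be written as an expression in the obvious way.

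Fix an assignment and let $b\ge L^3$. We define what it means to be
\emph{$b$-bounded}. An array or a network letter is $b$-bounded if its variables
have width $b$. A constant letter is always $b$-bounded. A thin letter $PQ$ of
order $n$ is $b$-bounded if
\begin{itemize}
\item $P$ and $Q$ have width $b$, and their blocks are $4b$-bounded;
\item $P$ vanishes outside its first $n/g^2$ columns, and $Q$ vanishes outside
its first $n/g^2$ rows.
\end{itemize}
An expression $S+PQ+cV$ is $b$-bounded if its letters are and $c$ has width $b$.
Note that $P$ has $n/g$ columns and uses only $n/g^2$ of them. We will need the
spare room in the next section.

\begin{corollary}\label{cor_expression}
Let $n$ be an order and let $X\in\Z^{n\times n}$ have width $b$, where
$L^3\le b\le N^{O(1)}$. Unless it gets stuck, the honest prover finds an
expression in fresh variables, and values for them, such that the expression is
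$4b$-bounded and has value $X$. If $n>n_0$, its coefficient satisfies
$c\ge2^{b-L^3}$.
\end{corollary}

\begin{proof}
The case $n=n_0$ is trivial. Otherwise apply Lemma~\ref{lemma_decomposition},
pad $P$ and $Q$ with zeros to inner dimension $n/g$, and recurse on their $2g$
blocks with $4b$ in place of $b$. The widths never exceed
$4^{e+1}b\le N^{O(1)}$.
\end{proof}

By induction on the order and \eqref{eq_small}, an expression of order $n$ has
at most $nn_0N^{o(1)}$ variables, and its description has length at most
$n^2N^{o(1)}$. If it is $b$-bounded, all its variables have width
$4^eb=bN^{o(1)}$.

\section{Verifying Matrix Identities}\label{sec_identities}

We now describe a verifier that replaces an identity between expressions by a
small system. It has three mutually recursive procedures, each of which appends
equations to the system. When the verifier \emph{asks for} an expression, the
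prover supplies one in fresh variables, without giving their values.

A \emph{word} is a product of at most four letters of the same order $n$. It is
\emph{alternating} if it has four letters which are, alternately, network and
constant letters. The procedure $\pTrace(\omega)$ takes a word $\omega$ that is
not alternating, and returns a variable that is forced to equal $\tr\omega$. We
first define the other two procedures in terms of it.

\subsection{Identities from Traces}

Let $E=\sum_i\gamma_i\omega_i$ be a sum of $O(1)$ terms. Here each $\omega_i$ is
a word of one or two letters, and each $\gamma_i$ is a product of $O(1)$
variables, up to sign. The procedure $\pZero(E)$ calls $\pTrace$ on all the
words $\omega_i^T\omega_j$, and writes $O(1)$ equations stating that
\[
\|E\|^2=\sum_{i,j}\gamma_i\gamma_j\tr(\omega_i^T\omega_j)=0 .
\]
The word $\omega_i^T\omega_j$ is alternating only if one of $\omega_i,\omega_j$
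has the form $VS$ and the other has the form $SV$, where $V$ stands for a
constant letter and $S$ for a network letter. We will never let both forms occur
in the same $E$.

The procedure $\pCheck(XY+Z=W)$ takes four expressions of order $n$. If $n=n_0$,
it calls $\pZero(XY+Z-W)$. Otherwise, the expansion of $XY+Z-W$ has exactly one
term of the form $VS$. This is $c_XV_XS_Y$, where the subscripts indicate the
expression from which a symbol comes. The verifier asks for an expression $R$
and calls $\pZero(V_XS_Y-R)$. It then calls $\pZero$ on the expansion with
$V_XS_Y$ replaced by $R$.

A \emph{step} of order $n$ is one call to $\pCheck$ of that order. With one step
the verifier can force two expressions to be equal. By first asking for $W$, it
can also obtain an expression for $XY+Z$ in one step.

\subsection{Computing Traces}

Let $\omega$ have order $n$. The procedure $\pTrace(\omega)$ uses the first of
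the following cases that applies.

\medskip
\noindent\textbf{Case 1: $n=n_0$.} The verifier writes out the computation of
the trace, using $O(n_0^3)$ equations.

\medskip
\noindent\textbf{Case 2: the prover chooses to open $\omega$.} The prover states
the values of all variables in $\omega$. The verifier computes the trace
numerically, and writes equations that fix these variables and the result.

\medskip
\noindent\textbf{Case 3: $\omega$ has no thin letter.} Since $\omega$ is not
alternating, some cyclic shift of it has the form $VS$, where $V$ is a product
of constant letters and $S$ is a product of network letters. Either product may
be empty. The verifier computes $V$, which has width $O(L^3)$. Now $\tr(VS)$ is
a sum over the at most $n2^{4\Delta}$ paths from inputs to outputs in the network
for $S$. Each path contributes the product of its labels times one entry of $V$.
Writing out this sum takes $nN^{o(1)}$ equations.

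\medskip
\noindent\textbf{Case 4: $\omega$ has a thin letter.} After a cyclic shift,
$\omega=A_j\cdots A_1PQ$ with $j\le3$. Thus $\tr\omega=\tr(QA_j\cdots A_1P)$.
Put $m=n/g$. A \emph{column} is a vertical list of expressions of order $m$, and
all steps below have order $m$. Starting from the column $U=P$, the verifier
multiplies $U$ on the left by $A_1,\ldots,A_j$ in turn. It then obtains an
expression for $QU$ in $g$ steps, and gets the trace of this expression by
calling $\pTrace$ on its letters. It remains to say how a column $U$ is
multiplied by each kind of letter.

\smallskip
\emph{(a) A thin letter $P'Q'$.} Compute $Q'U$ and then $P'(Q'U)$, in $2g$
steps.

\smallskip
\emph{(b) A network letter $S$.} Pad the network to $\lambda n$ vertices, and
list the inputs first and the outputs last. Let $\Gamma_{vu}$ be the sum of the
labels on the edges from $u$ to $v$. The verifier asks for a column $Z$ of
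$\lambda g$ blocks, enforces
\begin{equation}\label{eq_network}
Z=\Gamma Z+\begin{pmatrix}U\\0\end{pmatrix},
\end{equation}
and returns the last $g$ blocks of $Z$.

To enforce \eqref{eq_network}, write $\Gamma=D_1\Pi_1+D_2\Pi_2$, where the $D_i$
are diagonal matrices of variables and the $\Pi_i$ are permutation matrices.
This is possible because a bipartite multigraph of maximum degree $2$ is a union
of two matchings. Multiplication by $D_i$ takes $\lambda g$ steps.

Multiplication by $\Pi_i$ takes $O(\lambda g\log(\lambda g))$ steps, as follows.
The rows of any two blocks can be permuted among themselves in $O(1)$ steps,
using $0/1$ matrices. Colour each row according to whether its destination lies
in the upper or the lower half of the column. While two blocks contain both
colours, permute their rows so that one of them becomes monochromatic. The size
of each colour class is a multiple of $m$, so all blocks are monochromatic at
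the end. Now reorder the list of blocks and recurse on the two halves. A single
block is permuted in one step.

\smallskip
\emph{(c) A constant letter $V$.} Blockwise multiplication would take $g^2$
steps, which is too many. Instead we spread the digits of $U$ over its spare
columns. The entries of the product are then short, so it is enough to know $V$
modulo a short number $c$.

Divide the $m$ column positions into $g$ consecutive groups of equal size. Let
$K$ be the $m\times m$ zero-one matrix such that multiplying by $K$ on the right
adds all groups into the first and clears the others. The verifier does the
following.
\begin{enumerate}
\item It asks for a column $\widehat U$, takes a diagonal matrix $D$ of fresh
variables, and enforces $U=\widehat UDK$.
\item It asks for an expression $S'+P'Q'+cV'$ of order $n$, and calls
$\pZero(S'+P'Q'+cV'-V)$.
\item It asks for columns $\widehat W$ and $Z$. Using (a) and (b), it enforces
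$(S'+P'Q')\widehat U=\widehat W+cZ$.
\item It obtains $\|\widehat U\|^2$ and $\|\widehat W\|^2$ by $O(g)$ calls to
$\pTrace$ on words of two letters and order $m$. It then enforces
\begin{equation}\label{eq_range}
c^2>2\|\widehat W\|^2+2\|V\|^2\|\widehat U\|^2 .
\end{equation}
\item It returns $\widehat WDK$.
\end{enumerate}
This completes the description of the verifier.

\begin{lemma}\label{lemma_check}
Let $X,Y,Z,W$ be expressions of order $N$.
\begin{enumerate}
\item If $\pCheck(XY+Z=W)$ terminates, with any prover, then every assignment
that satisfies the equations it has written satisfies $XY+Z=W$.
\item Suppose the honest prover holds an assignment under which $XY+Z=W$ and the
four expressions are $b$-bounded, where $L^3\le b\le N^{O(1)}$. Unless the prover
gets stuck, the procedure terminates in time $N^5$ and writes at most
$N^{1.02+o(1)}$ equations. The prover extends its assignment to a solution of
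these equations of width $bN^{o(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Soundness.} Fix an assignment that satisfies the equations. We show, by
induction on the recursion, that each call to $\pTrace$ returns the true trace.
It then follows that $\pZero(E)$ forces $E=0$, since $E$ is an integer matrix
with $\|E\|=0$. So all steps are correct as well.

Only (b) and (c) need comment. In (b), the matrix $\Gamma$ is nilpotent. Hence
\eqref{eq_network} has a unique solution, and its last $n$ rows are $SU$. In
(c), items 2 and 3 give $\widehat W\equiv V\widehat U\pmod c$. By
\eqref{eq_range},
\[
\|\widehat W-V\widehat U\|^2\le2\|\widehat W\|^2+2\|V\|^2\|\widehat U\|^2<c^2 .
\]
Therefore $\widehat W=V\widehat U$, and $\widehat WDK=V\widehat UDK=VU$.

\smallskip
\emph{The honest prover.} The prover answers each request by applying
Corollary~\ref{cor_expression} to the intended value. With each call to
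$\pTrace$ it associates a \emph{type} $(n,a)$, where $n$ is the order and
$a\ge L^3$ is such that all letters of the word are $a$-bounded. It opens the
word exactly when $a\le g^2$.

An $a$-bounded letter has width $2aL$. In a network letter the same bound holds
for the path sums at internal vertices. Consequently, a step on $a$-bounded
expressions of order $n$ makes $O(1)$ calls of type $(n,4aL^2)$.

Consider Case 4 for a call of type $(n,a)$, so that $a>g^2$. Each column
$U=A_i\cdots A_1P$ has width $aL^2$ and, like $P$, vanishes outside its first
group of $m/g$ columns. In (c), put $a'=\lceil aL^2/g\rceil$ and $t=2^{a'}$.
Note that $a'\ge L^4$. Write the first group of $U$ as $\sum_{i<g}t^iU_i$, where
each $U_i$ has width $a'$. The prover takes
$\widehat U=(U_0\ \cdots\ U_{g-1})$, and lets $D$ equal $t^i$ on the group
holding $U_i$.

For item 2, the prover applies Corollary~\ref{cor_expression} to $V$, regarded
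as a matrix of width $3a'$. The resulting expression is $12a'$-bounded, and
\[
c\ge2^{3a'-L^3}>2n^2\,2^{L^3+a'}\ge2\|V\|\,\|\widehat U\| .
\]
Thus $\widehat W=V\widehat U$ and $Z=-V'\widehat U$ satisfy item 3 and
\eqref{eq_range}. By \eqref{eq_small} we have $12a'\le a/\sqrt g$. All the
matrices and scalars that arise directly in Case 4 have width $aL^{O(1)}$.

\smallskip
\emph{The cost.} We have shown that a call of type $(n,a)$ makes at most
\begin{itemize}
\item $gL^{O(1)}$ calls of type $(n/g,\ aL^{O(1)})$, and
\item $O(1)$ calls of type $(n,a'')$ with $a''\le a/\sqrt g$, from item 2 of (c).
\end{itemize}
A path in the recursion tree has at most $e$ calls of the first kind. Together
they multiply $a$ by at most $L^{O(e)}=N^{o(1)}$. Hence $a\le bN^{o(1)}$
throughout, which gives the bound on the width of the solution. It also follows
that a path has only $O(\log N/\log g)=O(e)$ calls of the second kind. So the
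tree has depth $O(e)$.

The sum of the orders of the children of a call is at most $L^{O(1)}$ times its
own order. Therefore the sum of the orders of all calls is at most
$NL^{O(e)}=N^{1+o(1)}$.

Apart from its recursive calls, a call of order $n$ writes at most
$nn_0^2N^{o(1)}$ equations and takes time $N^{3+o(1)}$. In Case 2 this holds
because the word has at most $nn_0N^{o(1)}$ variables, each of width
$4^eg^2=N^{o(1)}$. In the other cases it is clear from the description. Since
$n_0^2\le N^{0.02}$, the lemma follows.
\end{proof}

\section{Short Certificates for Nondeterministic Computations}
\label{sec_certificates}

We first use Lemma~\ref{lemma_check} to reduce the number of equations in a
system. It is well known that a matrix product contains superlinearly many
independent scalar products (see \cite{Str87}). A $3\times3$ example is enough
for our purpose.

\begin{lemma}\label{lemma_fewer}
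There is a verifier that transforms a system of $s\ge N^2$ equations into a new
system, which is solvable only if the old one is. Suppose the honest prover holds
a solution of width $b\ge N$, where $s,b\le N^{O(1)}$, and does not get stuck.
Then the transformation takes time $sN^4$, the new system has at most
$sN^{-0.23}$ equations, and the prover finds a solution of it of width
$bN^{0.01}$.
\end{lemma}

\begin{proof}
Add trivial equations so that their number $s'<2s$ is a power of $2$. Let
$v=(v_1,v_2,v_3,v_4)\in\Z^{4s'}$ list the values in the four positions of all
the equations. The system is solvable if and only if some $v$ satisfies
\begin{equation}\label{eq_vector}
v_1\circ v_2+v_3=v_4,\qquad \pi(v)=v,\qquad \mu\circ v=\nu .
\end{equation}
Here $\pi$ permutes the occurrences of each variable cyclically. The $0/1$ vector
$\mu$ marks the positions that hold a constant, and $\nu$ marks those that hold
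the constant $1$.

For $x,y\in\Z^4$ define
\[
\varphi(x)=\begin{pmatrix}x_1&x_2&0\\x_3&0&0\\0&0&x_4\end{pmatrix},\quad
\psi(y)=\begin{pmatrix}y_1&0&y_3\\0&y_2&0\\y_4&0&0\end{pmatrix},\quad
\text{so}\quad
\varphi(x)\psi(y)=
\begin{pmatrix}x_1y_1&x_2y_2&x_1y_3\\x_3y_1&0&x_3y_3\\x_4y_4&0&0\end{pmatrix}.
\]
Let $\chi$ read off the entries $(1,1),(1,2),(2,3),(3,1)$ of a $3\times3$
matrix. Let $\varphi^-$ read off the four entries that $\varphi$ fills. Put
$r=\lfloor\log_3N\rfloor$. By bilinearity,
\begin{equation}\label{eq_hadamard}
\chi^{\otimes r}\big(\varphi^{\otimes r}(x)\,\psi^{\otimes r}(y)\big)=x\circ y
\qquad\text{for all }x,y\in\Z^{4^r}.
\end{equation}
We cut vectors into pieces of length $4^r$. A piece $x$ is \emph{stored} as the
matrix $\varphi^{\otimes r}(x)$, padded with zeros to dimension $N$.

Consider a map on $3\times3$ matrices that moves four entries to four positions
and clears the rest. On one tensor factor it acts as
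$X\mapsto\sum_{i=1}^4A_iXB_i$, for fixed $0/1$ matrices $A_i,B_i$ that also
clear the padding. So its $r$th tensor power can be applied in $O(r)$ steps of
order $N$. The maps $\varphi\varphi^-$, $\psi\varphi^-$ and $\varphi\chi$ are of
this form.

The verifier asks for one expression for each piece of $v$, and applies
$(\varphi\varphi^-)^{\otimes r}$ to it. Whatever the prover supplied, the results
store some integer vector $v$. The following operations on stored vectors now
take $O(r)$ steps per piece.
\begin{itemize}
\item Addition, and testing equality.
\item The coordinatewise product, by \eqref{eq_hadamard}.
\item The map $\sigma_j$ that flips the $j$th bit of the index. It either
exchanges whole pieces or acts on one tensor factor.
\end{itemize}
By Bene\v{s}'s theorem \cite{Ben65}, any permutation of the $4s'$ coordinates is
a composition of $O(\log s)$ maps
$v\mapsto\eta\circ\sigma_j(v)+(\mathbf 1-\eta)\circ v$, where each $\eta$ is a
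$0/1$ vector. The prover supplies these vectors for $\pi$, and the verifier
checks them directly.

Hence \eqref{eq_vector} can be enforced in $O(s4^{-r}r\log s)$ steps. This is at
most $sN^{-1.26}$, because $\log_34>1.261$. The new system consists of the
equations written by these steps. The honest matrices have width $3b$, so
Corollary~\ref{cor_expression} and Lemma~\ref{lemma_check} give all the claims.
\end{proof}

We next trade the saving in the number of equations for a saving in width, and
repeat. The resulting certificates can be much shorter than any solution.

\begin{theorem}\label{thm_systems}
There is a verifier that, given a system of $s\ge N^2$ equations, runs in time
$sN^5$ and accepts only if the system is solvable. If the honest prover holds a
solution of width $b$, where $s,b\le N^{O(1)}$, then it either gets stuck or
makes the verifier accept.
\end{theorem}

\begin{proof}
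Suppose that $b>N$, and apply Lemma~\ref{lemma_fewer}. Put
$h=\lceil N^{0.1}\rceil$. In the resulting system, replace each variable $x$ by
a polynomial $x(\xi)=\sum_{i<h}x_i\xi^i$ with unknown coefficients, and leave
the constants unchanged. Replace each equation $xy+z=w$ by the polynomial
identity
\[
x(\xi)y(\xi)+z(\xi)-w(\xi)=(\xi-t)f(\xi).
\]
Here $t$ is one new variable common to all equations, and $f$ is a new unknown
polynomial of degree less than $2h$. Each identity takes $O(h^2)$ equations, so
there are $O(sN^{-0.03})\le s$ equations in all. Evaluation at $\xi=t$ turns any
solution of them into a solution of the previous system.

The honest prover takes $t=2^{\lceil bN^{0.01}/h\rceil}$ and expands its values
in base $t$, with $|x_i|\le t$. The left hand side then vanishes at $t$, so $f$
has integer coefficients $f_i$. The coefficients of the left hand side are
$O(ht^2)$, and they equal $f_{i-1}-tf_i$. By induction, $|f_i|=O(ht^2)$ as well.
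All values in the new solution are therefore $O(ht^3)$, and it has width
$bN^{-0.08}$.

Pad the system to $s$ equations and repeat, for as many rounds as the prover
requests. After $O(1)$ rounds the honest solution has width $N$. The prover then
states it, and the verifier checks it directly. With the honest prover the total
time is $O(sN^4)$. The verifier rejects if it reaches time $sN^5$.
\end{proof}

To use this theorem we must express a long computation by few equations in long
integers. The next lemma is a variant of the reduction of Manders and Adleman
\cite{MA78}.

\begin{lemma}\label{lemma_ma}
Let $\Phi(y,z)$ be a Boolean circuit in which $y$ has $a$ bits. In polynomial
time we can compute integers $K_0,K_1,K_2,K_3$ with the following property. For
every integer $y\in[0,2^a)$, there is a $z$ with $\Phi(y,z)=1$ if and only if
there is an integer $x$ such that
\[
0\le x\le K_1,\qquad K_2\mid x(K_1-x),\qquad K_3\mid x-y-K_0 .
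\]
\end{lemma}

\begin{proof}
Assume that all gates are NAND gates. For bits, $w''=\mathrm{NAND}(w,w')$ if and
only if $w+w'+2w''-w'''=2$ for some bit $w'''$. So acceptance by $\Phi$ is
expressed by linear equations $f_j(w)=k_j$ in bits $w_1,\ldots,w_r$, where
$|f_j(w)-k_j|\le3$ always, and $w_1,\ldots,w_a$ are the bits of $y$. Together
these conditions are equivalent to the single equation
\[
\sum_{i\le a}2^{i-1}w_i+2^a\sum_j4^jf_j(w)=y+K_0,
\qquad\text{where }K_0=2^a\sum_j4^jk_j .
\]
Write the left hand side as $\sum_i\alpha_iw_i$. Let $K_3$ be the least power of
$2$ that exceeds $\sum_i|\alpha_i|+|K_0|+2^a$. The equation holds if and only if
it holds modulo $K_3$.

Let $p_i$ be the $i$th odd prime, and let $m_i$ be its least power exceeding
$2rK_3$. Put $K_2=\prod_im_i$. Choose $u_i\in[1,2K_3]$, not divisible by $p_i$,
so that $\theta_i=u_iK_2/m_i$ is congruent to $\alpha_i$ modulo $K_3$. Put
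$K_1=\sum_i\theta_i$, and note that $K_1<K_2$.

We have $K_1\equiv\theta_i\pmod{m_i}$, so $p_i$ cannot divide both $x$ and
$K_1-x$. Thus $K_2\mid x(K_1-x)$ if and only if, for each $i$, $x$ is congruent
to $0$ or to $\theta_i$ modulo $m_i$. For $0\le x\le K_1$, this says precisely
that $x=\sum_iw_i\theta_i$ for some bits $w_i$. In that case
$x\equiv\sum_i\alpha_iw_i\pmod{K_3}$, and the lemma follows.
\end{proof}

Fix a universal nondeterministic multitape Turing machine $\mcU$. On an input
that begins with the code of a machine, $\mcU$ simulates that machine on the
whole input. For each fixed code, the overhead is at most logarithmic
\cite{HS66}. We assume that $\mcU$ idles once it has accepted.

\begin{lemma}\label{lemma_speedup}
There are an integer constant $C>20$ and a deterministic algorithm $\mcV$, which
is given $n_0$, with the following properties. Put $T=N^C$ and $\ell=N^2L$. For
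$|x|\le N^{20}$ and $z\in\{0,1\}^\ell$, the computation $\mcV(x,z)$ takes time
at most $T/N^{10}$. Moreover:
\begin{enumerate}
\item If $\mcV(x,z)$ accepts, then $\mcU$ accepts $x$ within $T$ moves.
\item If $\mcU$ accepts $x$ within $T$ moves, then the honest prover either gets
stuck or finds a $z$ such that $\mcV(x,z)$ accepts.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $u=N^{20}$. As in \cite{HPV77}, divide the tapes into segments of $u$ cells,
and the computation into $T/u$ epochs of $u$ moves. During an epoch, each head
stays within its initial segment and the two adjacent ones. Encode the contents
of a segment by an integer of $O(u)$ bits, with $0$ for a blank segment. One
more integer, the \emph{control}, encodes the state and the positions of the
heads within their segments.

The prover announces the segment shift, $-1$, $0$ or $1$, of each head in each
epoch. It also announces the final control, which must be accepting. The
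verifier introduces variables for the control and for the affected segments
after each epoch. The announced shifts tell it which earlier variable, or which
constant, holds each of them before the epoch.

The correctness of an epoch is thus a relation between $O(1)$ integers of $O(u)$
bits, including the shifts. Impose range conditions on these integers and
concatenate them into one integer $y$. The relation then has the form
$\exists z\,\Phi(y,z)$, for a circuit $\Phi$ of size $u^{O(1)}$ that is the same
for all epochs. By Lemma~\ref{lemma_ma}, each epoch costs $O(1)$ equations, once
$O(1)$ shared constants have been fixed. These constants can be computed in time
$u^{C'}$, where the integer $C'\ge1$ depends only on $\mcU$. Set $T=u^{C'+1}$.

The whole system, including the equations that fix the constants and the input,
has $O(T/u)$ equations. It is solvable for some announcement if and only if
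$\mcU$ accepts $x$ within $T$ moves. In that case it has a solution of width
$O(u^{C'})$, which the honest prover can find with its oracle.
Theorem~\ref{thm_systems} now gives a certificate whose length and verification
time are $O(T/N^{15})$.

It remains to shorten this certificate. We use the tree construction of
\cite{Kor21}. A string of $\ell$ bits can be read as an $N\times N$ matrix over
$\Z_q$, where $q=q_L$. A compression of this matrix, together with $q$, can be
written in
\[
\tfrac14N^2(L+O(1))+O(NL^2)\le\ell/2
\]
bits, and can be decoded in time $N^{3+o(1)}$. Pad the certificate to a fixed
length $2^j\ell=O(T/N^{15})$. The honest prover cuts it into strings of $\ell$
bits, and replaces each by a compression padded to $\ell/2$ bits. After $j$ such
rounds one string $z$ of $\ell$ bits remains.

The algorithm $\mcV$ decodes $z$ in time $O(T/N^{13})$, rejecting if some
description is malformed. It then verifies the resulting certificate.
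\end{proof}

\section{Finding an Incompressible Matrix}\label{sec_finding}

We can now find an input on which the honest prover must get stuck.

\begin{theorem}\label{thm_incompressible}
For every scale $(q_\beta)$ there is an $\FPNP$ algorithm that, on input $1^k$
with $k$ large enough, outputs $\beta\le k^{O(1)}$ and an incompressible
$n\times n$ matrix over $\Z_{q_\beta}$, where $k\le n\le k^{O(1)}$.
\end{theorem}

\begin{proof}
Let $n_0$ be the least power of $2$ that is at least $k^2$. Take $\mcV$, $T$ and
$\ell$ from Lemma~\ref{lemma_speedup}. Identify $\{0,1\}^\ell$ with
$\{0,\ldots,2^\ell-1\}$. For a machine code $\sigma$, write
$x_y=(\sigma,1^{n_0},y)$. Define a nondeterministic machine $\mcD$ that acts on
the input $x_y$ as follows.
\begin{enumerate}
\item If $\mcV(x_0,y)$ accepts, it rejects.
\item Otherwise, if $y=2^\ell-1$, it accepts.
\item Otherwise, it guesses $z\in\{0,1\}^\ell$, and accepts if $\mcV(x_{y+1},z)$
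does.
\end{enumerate}
Now let $\sigma$ be the code of $\mcD$. A nondeterministic multitape machine can
simulate a random access machine with polylogarithmic overhead \cite{GS89}. So
we may take $\mcD$ to run in time $T/N^9$. For large $k$, therefore, $\mcU$
accepts $x_y$ within $T$ moves if and only if $\mcD$ accepts $x_y$. Call such a
$y$ \emph{good}. The $\NP$ oracle decides whether a given $y$ is good.

We claim that we can find a good $y$ such that $\mcV(x_y,z)$ rejects for every
$z$.

Suppose first that $0$ is good. If $y<2^\ell-1$ is good, then $\mcV(x_{y+1},z)$
accepts for some $z$. By part 1 of Lemma~\ref{lemma_speedup}, $y+1$ is then good.
Hence every $y$ is good. By rule 1, $\mcV(x_0,y)$ rejects for every $y$, and so
$0$ is as required.

Suppose next that $0$ is not good. By part 1 of the same lemma, $\mcV(x_0,y)$
rejects for every $y$. So rule 1 never applies, and $2^\ell-1$ is good. Binary
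search finds a $y$ that is not good such that $y+1$ is good. By rule 3,
$\mcV(x_{y+1},z)$ rejects for every $z$, and so $y+1$ is as required.

Run the honest prover on the input just found. By part 2 of
Lemma~\ref{lemma_speedup}, it gets stuck. It thus outputs an incompressible
matrix whose dimension lies between $\sqrt{n_0}\ge k$ and $N=k^{O(1)}$.
\end{proof}

Combining this with Valiant's argument, we obtain our main result.

\begin{theorem}\label{thm_main}
In each of the following settings there is an $\FPNP$ algorithm that, on input
$1^k$ with $k$ large enough, outputs an $n\times n$ matrix $M$ with
$k\le n\le k^{O(1)}$. For every constant $c$, each linear circuit of depth at
most $c\log n$ that computes $M$ has size
$\Omega_c(n\log\log n/\log\log\log n)$.
\begin{itemize}
\item[(a)] The algorithm also outputs a prime $p$ of $n^{O(1)}$ bits. The matrix
and the circuit are over $\F_p$.
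\item[(b)] A prime $p$ is fixed in advance. The entries of $M$ are integers of
$n^{O(1)}$ bits. The labels of the circuit are arbitrary rational numbers whose
denominators are not divisible by $p$.
\end{itemize}
\end{theorem}

\begin{proof}
For (a), apply Theorem~\ref{thm_incompressible} to the scale of primes, and use
Lemma~\ref{lemma_valiant}. For (b), apply it to the scale of powers of $p$, and
represent the entries of the output by integers in $[0,q_\beta)$. A circuit for
this integer matrix, with labels as in (b), reduces modulo $q_\beta$ to a circuit
of the same size and depth. So Lemma~\ref{lemma_valiant} applies again.
\end{proof}

\section{Discussion}\label{sec_discussion}

We have shown that an $\NP$ oracle suffices to construct matrices that have no
linear circuits of linear size and logarithmic depth. The result falls short of
the strongest form of Valiant's problem in three ways.

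First, the algorithm chooses the modulus. The proof does not apply to a fixed
field such as $\F_2$. With the modulus $2$, Lemma~\ref{lemma_decomposition} would
need about $b$ rounds, and the low rank terms would add up to full rank. Nor does
the proof apply to arbitrary rational or complex labels, because the $J$
successive compressions in that lemma must all use the same modulus.

Second, we have not shown that our matrices are rigid in the usual sense. Part
(b) of Case 4 uses the fact that the sparse term has a network of nearly linear
size. It would be interesting to handle arbitrary matrices with $n^{1+\delta}$
nonzero entries.

Third, the oracle is used both to find compressions and to carry out the diagonal
argument. We do not know how to remove it. In particular, we obtain no
improvement to the polynomial-time algorithms for the Remote Point Problem.

\end{document}
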